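\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\pd}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\newenvironment{proof}{\noindent{\sl Proof:}\rm}{$\blacksquare$ \medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On area-preserving deformations of an attractive boundary:
Bareket's conjecture for convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider a particle confined to a planar domain and
attracted by its boundary, that is, the Robin Laplacian with a
negative boundary parameter. We prove that among convex domains of a
given area the disc is the unique maximizer of the ground state
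energy, for every value of the coupling constant. This settles the
convex planar case of a conjecture made by Bareket in 1977, which is
known to fail for general domains. The proof compares critical
couplings by means of a trial function obtained from a double
obstacle problem for the support function.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

An attractive interaction concentrated on a closed curve or surface
is expected to bind most weakly when its support is round. The model
result concerns $\delta$ interactions on planar loops of a fixed
length, where the circle maximizes the ground state energy
\cite{ex, ehl}; analogous inequalities hold for cones \cite{el} and
for $\delta'$ interactions \cite{lo}. Exner and Fraas \cite{ef}
showed that much depends on which geometric quantity is kept fixed.
For a critical $\delta$ interaction on a sphere, small radial
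deformations preserving the surface area produce a bound state, while
large ones need not.

The same contrast between small and large deformations appears in the
oldest problem of this type, in which the particle lives on one side
of the interaction support only. The Hamiltonian is then the
Laplacian in a bounded domain $\Omega\subset\R^2$ with the boundary
condition $\pd_n u=\alpha u$, $\alpha>0$. In 1977 Bareket \cite{ba}
conjectured that the disc has the largest ground state energy among
domains of a given \emph{area}. She verified this for a class of
nearly circular domains, and local maximality was later established
by Ferone, Nitsch and Trombetti \cite{fnt}. Freitas and
Krej\v{c}i\v{r}\'{\i}k \cite{fk} proved the conjecture for weak
coupling, and found that for strong coupling it is violated by
annuli.

One is thus led to ask for which domains the inequality holds at all
couplings. It is conjectured for simply connected ones, see
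\cite{afk} and the survey \cite{bfk}, but to the best of our
knowledge it has been open even for convex domains. The weaker
inequality with the perimeter fixed is known \cite{afk, bfnt}. For an
individual smooth convex domain the claim also follows from the
strong coupling asymptotics \cite{emp, pp} once $\alpha$ exceeds a
threshold depending on the domain. A related problem for triangles
was studied in \cite{klv}.

In this paper we prove Bareket's inequality for all convex planar
domains and all $\alpha>0$, and show that only the disc gives
equality. No smoothness and no closeness to the disc are assumed.

The difficulty is the following. The proofs in \cite{fk, afk, bfnt}
use trial functions depending only on the distance from the boundary,
a method which goes back to Payne and Weinberger \cite{pw}. At strong
coupling such functions see the average curvature of $\pd\Omega$,
which for a convex domain of a given area is \emph{largest} for the
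disc. The true ground state gains energy by moving to the places
where the curvature is high. We imitate this by measuring the
distance from another convex curve, which touches $\pd\Omega$ where
the latter is strongly curved and stays a fixed distance outside
where it is flat. The curve is found by solving an obstacle problem.

The paper is organized as follows. Sections \ref{sec:prelim} and
\ref{sec:crit} introduce the operator and its critical coupling, and
the results are stated in Section~\ref{sec:result}. Inequalities for
Bessel functions are collected in Section~\ref{sec:bessel}, the
obstacle problem is analyzed in Section~\ref{sec:obstacle}, and the
proof is completed in Section~\ref{sec:trial}.
Section~\ref{sec:example} recalls why some geometric hypothesis is
needed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Attractive interaction on a boundary}
\label{sec:prelim}

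Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $\nu$
be the arc length measure on $\pd\Omega$. For $\alpha>0$ the
quadratic form
$$
u\mapsto\int_\Omega|\nabla u|^2\,\dd x
-\alpha\int_{\pd\Omega}|u|^2\,\dd\nu\,,\qquad u\in H^1(\Omega)\,,
$$
is closed and bounded from below. The associated self-adjoint
operator $\mathsf H_\alpha$ acts as $-\Delta$ with the boundary
condition $\pd_n u=\alpha u$, where $n$ is the outer normal. It has
compact resolvent. Its lowest eigenvalue $\lambda_1(\Omega,\alpha)$
is negative and simple, and the eigenfunction can be chosen positive.

We describe the size of $\Omega$ by the \emph{area radius} $R$ and
the \emph{perimeter excess} $\varepsilon$,
\begin{equation}\label{radii}
|\Omega|=\pi R^2\,,\qquad \nu(\pd\Omega)=2\pi(R+\varepsilon)\,.
\end{equation}
By the isoperimetric inequality, $\varepsilon>0$ unless $\Omega$ is a
disc. The disc of radius $R$ is denoted by $D_R$.

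%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Criticality}
\label{sec:crit}

As in \cite{ef}, it is convenient to fix the energy and to compare
the couplings at which it is reached. For $\kappa>0$ we define the
\emph{critical coupling} of $\mathsf H_\alpha+\kappa^2$ by
\begin{equation}\label{crit}
\alpha_c(\Omega,\kappa):=\min_{u\in H^1(\Omega)}
\frac{\int_\Omega(|\nabla u|^2+\kappa^2|u|^2)\,\dd x}
{\int_{\pd\Omega}|u|^2\,\dd\nu}\,.
\end{equation}
By the variational principle, $\lambda_1(\Omega,\alpha)<-\kappa^2$ if
and only if $\alpha>\alpha_c(\Omega,\kappa)$, and
$\lambda_1(\Omega,\alpha)=-\kappa^2$ if and only if
$\alpha=\alpha_c(\Omega,\kappa)$. Scaling gives
$\alpha_c(\Omega,\kappa)=\kappa\,\alpha_c(\kappa\Omega,1)$.

For the disc the minimizer is $I_0(\kappa|x|)$, where $I_0$ is the
modified Bessel function. With the notation
$$
U:=I_0\,,\qquad \Lambda:=U'/U\,,
$$
which will be kept throughout, we have
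$\alpha_c(D_R,\kappa)=\kappa\Lambda(\kappa R)$. The fixed-perimeter
theorem of \cite{afk} says that
$\alpha_c(\Omega,\kappa)\le\kappa\Lambda(\kappa(R+\varepsilon))$.
The function $\Lambda$ is increasing, and our task is to remove
$\varepsilon$ from this bound.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}
\label{sec:result}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded convex domain of area $\pi R^2$.
Then
$$
\lambda_1(\Omega,\alpha)\le\lambda_1(D_R,\alpha)
$$
for every $\alpha>0$. If equality holds for some $\alpha>0$, then
$\Omega$ is a disc.
\end{theorem}

We will prove it in the following equivalent form, which says that
the trace map $H^1(\Omega)\to L^2(\pd\Omega)$ has the smallest norm
for the disc.

\begin{theorem}\label{thm:crit}
If a bounded convex domain $\Omega\subset\R^2$ of area $\pi R^2$ is
not a disc, then $\alpha_c(\Omega,1)<\Lambda(R)$.
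\end{theorem}

To deduce Theorem~\ref{thm:main}, write
$\lambda_1(D_R,\alpha)=-\kappa^2$, so that
$\alpha=\kappa\Lambda(\kappa R)$. If $\Omega$ is not a disc,
Theorem~\ref{thm:crit} applied to $\kappa\Omega$ gives
$\alpha_c(\Omega,\kappa)<\alpha$, that is,
$\lambda_1(\Omega,\alpha)<-\kappa^2$.

\begin{remark}
{\rm The proof uses both convexity and the dimension. It does not
decide the conjecture for nonconvex simply connected domains, nor its
analogue for convex bodies in higher dimensions.}
\end{remark}

From now on $\kappa=1$, the number $R>0$ is arbitrary but fixed, and
$$
\beta:=\Lambda(R)\,,\qquad
\mathsf Q(u):=\int_\Omega(|\nabla u|^2+u^2)\,\dd x
-\beta\int_{\pd\Omega}u^2\,\dd\nu\,.
$$
We have to show that $\mathsf Q$ takes a negative value.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bessel function inequalities}
\label{sec:bessel}

All the estimates will be expressed through the functions
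$$
B(s):=\int_0^s\frac{U(t)U'(t)}{t}\,\dd t\,,\qquad
b(s):=\frac{B(s)}{s}\,.
$$
The classical expansion $U(s)^2=\sum_{j\ge0}\binom{2j}{j}y^j/(j!)^2$,
where $y=s^2/4$, gives
\begin{equation}\label{series}
b(s)=\frac12+\frac y4+\frac{y^2}{12}+\frac{5y^3}{288}
+\frac{7y^4}{2880}+\cdots\,,
\end{equation}
with all coefficients positive. In particular, $B$ is increasing, and
$B<sB'=UU'$ for $s>0$. Using the equation $U''+U'/s=U$ one checks by
differentiation that
\begin{equation}\label{Bid}
B=s(U^2-U'^2)-UU'=sU^2\Lambda'\,,
\end{equation}
and that the energy density $\mathcal E:=U'^2+U^2$ satisfies
\begin{equation}\label{Eid}
\int_0^s\mathcal E(t)\,\dd t=U(s)U'(s)+B(s)\,,\qquad
\int_0^s t\,\mathcal E(t)\,\dd t=sU(s)U'(s)\,.
\end{equation}
Note also that $\mathcal E$ is increasing and $\mathcal E(0)=1$.

\begin{lemma}\label{lem:bessel}
(a) For $0<s\le R$ we have
$$
U(s)^2\big(\beta-\Lambda(s)\big)\ge
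\frac13\Big(1-\frac{s^3}{R^3}\Big)B(s)\,.
$$
(b) The function $s^{-5}\big(b(s)-\frac9{10}\big)$ is increasing on
$(0,\infty)$.
\end{lemma}

\begin{proof}
(a) We first show that $s^4\Lambda'(s)$ is increasing. Put
$p=s\Lambda$ and $z=s^2\Lambda'=s^2-p^2-p$. Then
$$
sp'=p+z\,,\qquad sz'=p-(2p-1)z\,,
$$
and $0<z<p$ by (\ref{Bid}) and $B<UU'$. We have $z(0)=0$. At a first
point where $z=1$ we would get $sz'=1-p<0$, which is impossible, so
$z<1$ everywhere.

Now $(s^4\Lambda')'=sv$ with $v=p-(2p-3)z$, and $v>0$ for small
$s>0$. At a first positive zero of $v$ we would have $sz'=-2z$, and
$p>3$ because $z<1$. Hence
$$
sv'=2p-(p+z)(2z-1)\ge2p-(p+1)>0
$$
at that point, which is again impossible. Thus $v>0$, and by
(\ref{Bid})
$$
U(s)^2\big(\beta-\Lambda(s)\big)
=\frac{B(s)}{s}\int_s^R\frac{\Lambda'(t)}{\Lambda'(s)}\,\dd t
\ge\frac{B(s)}{s}\int_s^R\frac{s^4}{t^4}\,\dd t\,,
$$
which is the claim.

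(b) We need $sb'-5b+\frac92>0$. The operator $s\frac{\dd}{\dd s}-5$
multiplies $y^j$ by $2j-5$, so (\ref{series}) yields
\begin{align*}
sb'-5b+\frac92&\ge2-\frac{3y}4-\frac{y^2}{12}+\frac{5y^3}{288}
+\frac{7y^4}{960}\\
&=\frac{19}{320}+\frac{\xi}{160}
+\xi^2\Big(\frac7{15}+\frac{151\,\xi}{1440}+\frac{7\xi^2}{960}\Big)\,,
\qquad \xi:=y-3\,.
\end{align*}
Since $\xi\ge-3$, the last bracket exceeds $\frac17$, and the
polynomial $\frac{19}{320}+\frac{\xi}{160}+\frac{\xi^2}{7}$ has no
real zeros.
\end{proof}

The trial function will depend on one parameter $r\in(0,R]$. We
associate with it the quantities
\begin{equation}\label{param}
\begin{gathered}
w:=R-r\,,\qquad q:=\frac rR\,,\qquad m:=\frac{rw}{r+3w}\,,\\
a_r:=\frac{2+q^3}{3}\,B(r)-r\,,\qquad
Z:=w^2\Big(\frac12+\frac{B(r)}R\Big)\,,
\end{gathered}
\end{equation}
in particular $a_R=B(R)-R$, and the function
$$
F(\mu):=\frac{(\mu+w)(2\mu+w)}{r-2\mu}\,,\qquad 0\le\mu<\frac r2\,.
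$$
It is convex, being a product of nonnegative increasing convex
functions. We have $m<r/3$, and with $\sigma:=w/r$ a direct
computation gives
\begin{equation}\label{Fm}
F(0)=\frac{w^2}r\,,\qquad
F(m)=\frac{3w^2}{r}\,\frac{2+3\sigma}{1+3\sigma}\,,\qquad
m+F(m)=m(1+3\sigma)^2\,.
\end{equation}

\begin{lemma}\label{lem:key}
If $0<r<R$ and $a_r\ge0$, then $Z+a_rF(m)<(a_R-a_r)m$.
\end{lemma}

\begin{proof}
Write $b=b(r)$ and $\omega=(2+q^3)/3$, and note that
$q=(1+\sigma)^{-1}$. The assumption $a_r\ge0$ means that
$b\ge1/\omega$. After moving $a_rm$ to the left and dividing by $rm$,
the claim becomes
$$
\sigma(1+3\sigma)\Big(\frac12+qb\Big)+(\omega b-1)(1+3\sigma)^2
<(1+\sigma)\big(b(R)-1\big)\,.
$$
By Lemma~\ref{lem:bessel}(b) it is enough to prove that
\begin{equation}\label{affine}
\sigma(1+3\sigma)\Big(\frac12+qb\Big)+(\omega b-1)(1+3\sigma)^2
<\Big(b-\frac9{10}\Big)(1+\sigma)^6-\frac{1+\sigma}{10}
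\end{equation}
for all real $b\ge1/\omega$. Both sides are affine in $b$, so we
compare the slopes and the values at $b=1/\omega$.

Taylor's formula gives $q^3\le1-3\sigma+6\sigma^2$, hence
$\omega\le1-\sigma+2\sigma^2$. Since also $q,\omega\le1$, the slope
on the left is at most
$$
(\sigma+3\sigma^2)+(1-\sigma+2\sigma^2)+(6\sigma+9\sigma^2)
=1+6\sigma+14\sigma^2<(1+\sigma)^6\,.
$$
Next let $b=1/\omega$. We have $q\le\omega$ because $3q\le2+q^3$, so
the left side of (\ref{affine}) is at most
$\frac32\sigma+\frac92\sigma^2$. As
$1/\omega\ge2-\omega=1+(1-q^3)/3$, the right side is at least
$$
\frac{(1+\sigma)^6-(1+\sigma)}{10}
+\frac{(1+\sigma)^6-(1+\sigma)^3}{3}
\ge\frac32\,\sigma+\frac{11}2\,\sigma^2\,.
$$
This proves (\ref{affine}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An obstacle problem for the support function}
\label{sec:obstacle}

In this section $\Omega$ is convex and satisfies (\ref{radii}), and
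its boundary is smooth with positive curvature. Functions of the
angle $\theta$ are $2\pi$-periodic. Integrals in $\theta$ are taken
over a period, and $\av{f}$ is the mean value of $f$. We put
$e_\theta=(\cos\theta,\sin\theta)$ and
$e_\theta^\perp=(-\sin\theta,\cos\theta)$.

Let $h(\theta)=\sup_{x\in\Omega}x\cdot e_\theta$ be the support
function. The boundary point with normal $e_\theta$ is
$he_\theta+h'e_\theta^\perp$, the radius of curvature there is
$\rho=h''+h>0$, and $|\Omega|=\mathcal A(h)$, where
$$
\mathcal A(f):=\frac12\int(f^2-f'^2)\,\dd\theta\,.
$$
For these and other standard facts about convex bodies see
\cite{sch}.

\begin{proposition}\label{prop:obstacle}
For any $r\in(0,R]$ there are a function $G$ with Lipschitz
derivative and a Lipschitz function $g$ with values in $[r,R]$ such
that, with
$$
\eta:=G''+G\,,\qquad
X(\theta,t):=(G(\theta)+t)\,e_\theta+G'(\theta)\,e_\theta^\perp\,,
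$$
the following holds.
\begin{itemize}
\item[(i)] The map $\theta\mapsto X(\theta,g(\theta))$ traverses
$\pd\Omega$ once counterclockwise, and $g+\eta>0$ almost everywhere.
\item[(ii)] Almost everywhere, $\eta>0$ implies $g=r$, and $\eta<0$
implies $g=R$.
\item[(iii)] $G+R$ is the support function of a convex body
$L\supset\Omega$.
\end{itemize}
\end{proposition}

\begin{proof}
For $r=R$ we take $G=h-R$ and $g=R$. Let $r<R$, and let $G$ minimize
$\int(G'^2-G^2)\,\dd\theta$ among periodic $H^1$ functions with
$$
h-R\le G\le h-r\,.
$$
A minimizer exists because minimizing sequences are bounded in $H^1$.
The function $\zeta=h-G$ takes values in $[r,R]$. One-sided
variations show that, in the sense of distributions,
\begin{equation}\label{signs}
\eta\le0\ \text{ on }\{\zeta>r\}\,,\qquad
\eta\ge0\ \text{ on }\{\zeta<R\}\,.
\end{equation}
We call $\theta$ a contact point if $\zeta(\theta)\in\{r,R\}$, and we
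call the components of the remaining open set free intervals. On a
free interval $\eta=0$ and $\zeta''+\zeta=\rho$.

Near a point where $\zeta=r$, the distribution
$\zeta''=\rho-\zeta-\eta$ is bounded above by (\ref{signs}). Thus
$\zeta$ is semiconcave there, and since it has a minimum at the
point, it is differentiable at it with $\zeta'=0$. The same holds at
points where $\zeta=R$, by semiconvexity. As $\zeta'$ vanishes at all
contact points and $\zeta''$ is uniformly bounded on the free
intervals, $\zeta'$ is Lipschitz, and so is $G'$. Moreover,
$\zeta''=0$ at almost every contact point.

Put $Y(\theta)=Ge_\theta+G'e_\theta^\perp$. Since
$Y'=\eta\,e_\theta^\perp$, this point is constant on each free
interval. We have
$$
he_\theta+h'e_\theta^\perp
=Y(\theta)+\sqrt{\zeta^2+\zeta'^2}\;e_{T(\theta)}\,,\qquad
T(\theta):=\theta+\arctan\frac{\zeta'}{\zeta}\,.
$$
The derivative $T'=\zeta(\zeta+\zeta'')/(\zeta^2+\zeta'^2)$ lies
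between two positive constants, because $\zeta+\zeta''$ equals $\rho$
on the free intervals and $\zeta$ at almost every contact point.
Hence $T$ is a bi-Lipschitz homeomorphism of the circle. It fixes the
contact points, so it maps each free interval onto itself, and
therefore $Y\circ T=Y$. If there are no contact points, $Y$ is
constant and this is trivial.

Define $g$ by $g\circ T=\sqrt{\zeta^2+\zeta'^2}$. Then
$X(T(\theta),g(T(\theta)))$ is the boundary point with normal
$e_\theta$. On the free intervals $g+\eta=g>0$. At contact points
$g=\zeta$, so $g+\eta=\rho>0$ at almost all of them. This proves (i),
and (ii) follows from (\ref{signs}).

Clearly $g\ge r$, while
$G+g=X(\theta,g)\cdot e_\theta\le h\le G+R$ gives $g\le R$. Finally,
$(G+R)''+(G+R)=\eta+R\ge\eta+g>0$ and $G+R\ge h$, which is (iii).
\end{proof}

We record two area formulas. The curve in (i) has velocity
$g'e_\theta+(g+\eta)e_\theta^\perp$. Green's formula and an
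integration by parts give
\begin{equation}\label{area}
|\Omega|=\frac12\int\big[(G+g)(g+\eta)-G'g'\big]\dd\theta
=\mathcal A(G)+\int\!\!\int_0^{g(\theta)}(t+\eta)\,\dd t\,\dd\theta\,.
\end{equation}
Similarly, for a constant $\tau$,
\begin{equation}\label{steiner}
\mathcal A(G+\tau)
=\mathcal A(G)+\int\!\!\int_0^{\tau}(t+\eta)\,\dd t\,\dd\theta\,.
\end{equation}
Let $\eta_\pm=\max(\pm\eta,0)$ and $d=R-g$, so that $0\le d\le w$,
and set
\begin{equation}\label{mpm}
m_\pm:=\av{\eta_\pm}\,,\qquad
\varepsilon':=\av{g+\eta}-R=m_+-m_--\av{d}\,.
\end{equation}
The number $m_-$ measures how much the curvature of $\pd L$ exceeds
$1/R$. The next lemma shows that it cannot be small when
$\varepsilon'$ is large. For $r=R$ this is a special case of the
inequalities of Green and Osher \cite{go}.

\begin{lemma}\label{lem:excess}
We have $\varepsilon'\le\varepsilon$. If $m_-<r/2$, then also
$\varepsilon'\le F(m_-)$.
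\end{lemma}

\begin{proof}
The speed of the boundary curve is at least $g+\eta$, which gives the
first claim. For the second, let $k$ be the even periodic function
equal to $(\pi-\theta)\sin\theta/(2\pi)$ on $[0,2\pi]$. It satisfies
$k''+k=\delta_0-\pi^{-1}\cos\theta$, with $\delta_0$ the Dirac mass.
Moreover $0\le k\le1/\pi$, since
$\max_{[0,\pi]}t\sin t=1.81\ldots<2$.

The function $\eta$ is orthogonal to $\cos\theta$ and $\sin\theta$,
so $G-k*\eta$ is a linear combination of these two functions.
Consequently
\begin{align*}
\mathcal A(G)&=\frac12\int G\eta\,\dd\theta
=\frac12\iint k(\theta-\varphi)\,\eta(\theta)\eta(\varphi)\,
\dd\theta\,\dd\varphi\\
&\ge-\iint k(\theta-\varphi)\,\eta_+(\theta)\eta_-(\varphi)\,
\dd\theta\,\dd\varphi\ \ge\ -4\pi m_+m_-\,.
\end{align*}
By Proposition~\ref{prop:obstacle}(ii), formula (\ref{area}) divided
by $2\pi$ reads
$$
\frac{R^2}2=\frac{\mathcal A(G)}{2\pi}
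+\frac{\av{(R-d)^2}}2+rm_+-Rm_-\,.
$$
In view of (\ref{mpm}) this gives
$$
R\varepsilon'=wm_+-\frac{\mathcal A(G)}{2\pi}-\frac{\av{d^2}}2
\le m_+(2m_-+w)\le(m_-+w+\varepsilon')(2m_-+w)\,,
$$
that is, $(r-2m_-)\,\varepsilon'\le(m_-+w)(2m_-+w)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The trial function}
\label{sec:trial}

We keep the assumptions and notation of the previous section and
define
$$
\varrho(x):=\max_\theta\big(x\cdot e_\theta-G(\theta)\big)\,,\qquad
u(x):=U\big(\max\{\varrho(x),0\}\big)\,.
$$
The function $\varrho$ is $1$-Lipschitz. In $L$ it equals
$R-\mathrm{dist}(x,\pd L)$, so in $\Omega$ we have $\varrho\le R$,
and $|\nabla\varrho|=1$ almost everywhere. Directly from the
definition,
\begin{equation}\label{lower}
\varrho(X(\theta,t))\ge t\,.
\end{equation}

\begin{proposition}\label{prop:energy}
For every $r\in(0,R]$ we have
\begin{equation}\label{energy}
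\frac{\mathsf Q(u)}{2\pi}\le Z+a_r\varepsilon'-(a_R-a_r)\,m_-
-B(r)(\varepsilon-\varepsilon')\,.
\end{equation}
\end{proposition}

\begin{proof}
We begin with the areas of the level sets of $\varrho$. For
$0\le\tau\le R$, the set $L_\tau=\{\varrho\le\tau\}$ is the inner
parallel body of $L$ at distance $s=R-\tau$. We claim that
\begin{equation}\label{inner}
|L_\tau|\ge|L|-Ps+\pi s^2=\mathcal A(G+\tau)\,,
\end{equation}
where $P$ is the perimeter of $L$. If $s$ does not exceed the
inradius of $L$, then $L_\tau+D_s\subset L$, so the perimeter of
$L_\tau$ is at most $P-2\pi s$. Integration in $s$ gives
(\ref{inner}) in this range. For $s$ between the inradius and the
circumradius, $|L|-Ps+\pi s^2\le0$ by Bonnesen's inequality
\cite{os}. There are no other cases, because $|L|\ge\pi R^2$ forces
the circumradius to be at least $R$.

Next let $x\in L_\tau\setminus\overline\Omega$. The closed curve
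$\theta\mapsto X(\theta,g(\theta)+c)$ has winding number zero about
$x$ for $c=0$, and winding number one for large $c$. Hence
$x=X(\theta,t)$ for some $\theta$ and some $t>g(\theta)$, and
$t\le\tau$ by (\ref{lower}). The map $X$ is locally Lipschitz, and
for $t>g$ its Jacobian has modulus $t+\eta$. The area formula yields
\begin{equation}\label{shell}
|L_\tau\setminus\Omega|\le
\int_{\{g<\tau\}}\int_g^\tau(t+\eta)\,\dd t\,\dd\theta\,.
\end{equation}
Combining (\ref{area}), (\ref{steiner}), (\ref{inner}) and
(\ref{shell}) we obtain
$$
|\Omega\cap\{\varrho>\tau\}|
=|\Omega|-|L_\tau|+|L_\tau\setminus\Omega|
\le\int_{\{g>\tau\}}\int_\tau^g(t+\eta)\,\dd t\,\dd\theta\,.
$$
Since $\mathcal E'\ge0$ and $\mathcal E(0)=1$, it follows from this
bound and (\ref{Eid}) that
\begin{align*}
\int_\Omega(|\nabla u|^2+u^2)\,\dd x
&=|\Omega|+\int_0^R\mathcal E'(\tau)\,
|\Omega\cap\{\varrho>\tau\}|\,\dd\tau\\
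&\le\pi R^2+\int\!\!\int_0^g(\mathcal E(t)-1)(t+\eta)\,
\dd t\,\dd\theta\\
&=\int\Big[UU'(g)\,(g+\eta)+\frac{R^2-g^2}2
+\big(B(g)-g\big)\eta\Big]\dd\theta\,.
\end{align*}

On the boundary, $u\ge U(g)\ge U(r)$ by (\ref{lower}). The speed of
the boundary curve is at least $g+\eta$, and the difference of the
two has mean value $\varepsilon-\varepsilon'$. Therefore
$$
\int_{\pd\Omega}u^2\,\dd\nu\ge\int U(g)^2(g+\eta)\,\dd\theta
+2\pi U(r)^2(\varepsilon-\varepsilon')\,.
$$
Put $N(s)=U(s)^2(\beta-\Lambda(s))$, and note that
$\beta U(r)^2\ge UU'(r)\ge B(r)$. The last two estimates give
\begin{multline}\label{pre}
\frac{\mathsf Q(u)}{2\pi}\le
\Big\langle\frac{R^2-g^2}2-gN(g)\Big\rangle\\
+\big\langle\big(B(g)-g-N(g)\big)\eta\big\rangle
-B(r)(\varepsilon-\varepsilon')\,.
\end{multline}

Where $\eta<0$ we have $g=R$, and the coefficient of $\eta$ equals
$a_R$. Where $\eta>0$ we have $g=r$, and the coefficient is at most
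$a_r$ by Lemma~\ref{lem:bessel}(a). By (\ref{mpm}), the second mean
value in (\ref{pre}) is thus at most
$$
a_rm_+-a_Rm_-=a_r\av{d}+a_r\varepsilon'-(a_R-a_r)\,m_-\,.
$$
It remains to add $a_r\av{d}$ to the first mean value.
Lemma~\ref{lem:bessel}(a) and $g\ge r$ give
$$
gN(g)\ge\frac d3\Big(\frac gR+\frac{g^2}{R^2}+\frac{g^3}{R^3}\Big)B(g)
\ge\frac d3\,(q+q^2+q^3)\,B(r)\,.
$$
Hence, pointwise,
$$
\frac{R^2-g^2}2-gN(g)+a_rd
\le d\Big(w-\frac d2\Big)+d\,\frac{(1-q)(2+q)}3\,B(r)\le Z\,,
$$
where we have used $0\le d\le w$ and $1-q=w/R$. This proves
(\ref{energy}).
\end{proof}

\noindent We can now give the \emph{proof of Theorem~\ref{thm:crit}}.
Let $\Omega$ be any bounded convex domain of area $\pi R^2$ other
than a disc, so that $\varepsilon>0$.

Choose convex domains $\Omega_j$ of the same area, with smooth
boundaries of positive curvature, which converge to $\Omega$ in the
Hausdorff metric. Their arc length measures converge weakly to $\nu$,
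and in particular $\varepsilon_j\to\varepsilon$. For a fixed $r$, let
$u_j$ be the trial functions constructed above and $\mathsf Q_j$ the
corresponding forms. The functions $\varrho_j$ are $1$-Lipschitz and
take values in $[r,R]$ on $\pd\Omega_j$. A subsequence of $u_j$
therefore converges to a function $u\ge1$, locally uniformly and
weakly in $H^1_{\mathrm{loc}}(\R^2)$. By weak lower semicontinuity,
\begin{equation}\label{limit}
\mathsf Q(u)\le\limsup_{j\to\infty}\mathsf Q_j(u_j)\,.
\end{equation}
The choice of $r$ depends on the sign of $a_R$.

\smallskip
\noindent (a) \emph{Let $a_R\le0$}, which happens for $R$ up to about
$2.26$. This is the weak coupling regime, where the method of
\cite{fk} suffices. We take $r=R$. Then $Z=0$ and
$\varepsilon_j'=\varepsilon_j$, so (\ref{energy}) and (\ref{limit})
give $\mathsf Q(u)\le2\pi a_R\varepsilon\le0$ for
$u=U(R-\mathrm{dist}(\cdot,\pd\Omega))$. Thus
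$\alpha_c(\Omega,1)\le\beta$.

In the case of equality $u$ would minimize (\ref{crit}). It would
then be smooth in $\Omega$, and its gradient would vanish at its
interior minimum. However, the inradius of $\Omega$ is smaller than
$R$, so $|\nabla u|$ is bounded away from zero almost everywhere.
Hence the inequality is strict.

\smallskip
\noindent (b) \emph{Let $a_R>0$}. The quantities $a_r$ and $F(m)$
depend continuously on $r$. We have $F(m)=0$ at $r=R$, and $a_r<0$
for small $r$ by (\ref{series}). Decrease $r$ from $R$ until either
$a_r=0$ or $F(m)=\varepsilon$ for the first time. This gives an
$r\in(0,R)$ with
\begin{equation}\label{choice}
a_r\ge0\,,\qquad F(m)\le\varepsilon\,,\qquad
a_r\varepsilon=a_rF(m)\,.
\end{equation}
By Lemma~\ref{lem:key} we have $a_R>a_r$ and
$$
\Xi_*:=Z+a_r\varepsilon-(a_R-a_r)\,m<0\,.
$$
Consider also the convex function
$$
\Xi(\mu):=Z+a_rF(\mu)-(a_R-a_r)\,\mu
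-B(r)\big(\varepsilon-F(\mu)\big)\,,\qquad 0\le\mu\le m\,.
$$
By (\ref{choice}), $\Xi(m)\le\Xi_*<0$. Moreover, (\ref{choice}) and
(\ref{Fm}) give $\varepsilon-F(0)\ge2w^2/r$, so that
$$
\Xi(0)\le w^2\Big[\frac12+b(r)+\big(b(r)-1\big)-2b(r)\Big]
=-\frac{w^2}2<0\,.
$$

Now apply (\ref{energy}) to $\Omega_j$ with this $r$. The right side
is increasing in $\varepsilon'$ and decreasing in $m_-$. If
$m_-\ge m$, we use $\varepsilon'\le\varepsilon_j$ and find that it is
at most $\Xi_*+a_r|\varepsilon_j-\varepsilon|$. If $m_-<m$, we use
$\varepsilon'\le F(m_-)$ from Lemma~\ref{lem:excess} and find that it
is at most $\Xi(m_-)+B(r)|\varepsilon_j-\varepsilon|$. Since $\Xi$ is
convex, (\ref{limit}) yields
$$
\frac{\mathsf Q(u)}{2\pi}\le\max\{\Xi_*,\,\Xi(0),\,\Xi(m)\}<0\,.
$$
Hence $\alpha_c(\Omega,1)<\beta$, and Theorems \ref{thm:crit} and
\ref{thm:main} are proved. $\blacksquare$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
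\section{A nonconvex example}
\label{sec:example}

For completeness we recall, in the present notation, the observation
of Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{fk} which shows that
Theorem~\ref{thm:crit} does not extend to arbitrary area-preserving
deformations. The annulus $\Omega=\{R<|x|<\sqrt2R\}$ has area
$\pi R^2$. With $K_0,K_1$ the Macdonald functions, put
$$
v(x)=I_0(|x|)+cK_0(|x|)\,,\qquad
c=\frac{I_1(R)+\beta I_0(R)}{K_1(R)-\beta K_0(R)}\,.
$$
Then $v>0$, $\Delta v=v$, and $\pd_nv=\beta v$ on the inner circle.
Since $K_1>K_0$ and $\Lambda(s)=1-\frac1{2s}+\mathcal O(s^{-2})$, we
have $c=\mathcal O(Re^{2R})$ as $R\to\infty$. On the outer circle,
therefore,
$$
\frac{\pd_nv}{v}=\Lambda(\sqrt2R)
+\mathcal O\big(Re^{-2(\sqrt2-1)R}\big)>\beta
$$
for large $R$. If $\phi$ is the positive minimizer in (\ref{crit}),
Green's formula gives
$$
\alpha_c(\Omega,1)\int_{\pd\Omega}\phi v\,\dd\nu
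=\int_{\pd\Omega}\phi\,\pd_nv\,\dd\nu
>\beta\int_{\pd\Omega}\phi v\,\dd\nu\,.
$$
Thus $\alpha_c(\Omega,1)>\Lambda(R)$, and at strong coupling the
annulus binds more weakly than the disc of the same area.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{afk} P.R.S.~Antunes, P.~Freitas, D.~Krej\v{c}i\v{r}\'{\i}k:
Bounds and extremal domains for Robin eigenvalues with negative
boundary parameter, \emph{Adv. Calc. Var.} \textbf{10} (2017),
357--379.

\bibitem{ba} M.~Bareket: On an isoperimetric inequality for the first
eigenvalue of a boundary value problem, \emph{SIAM J. Math. Anal.}
\textbf{8} (1977), 280--287.

\bibitem{bfnt} D.~Bucur, V.~Ferone, C.~Nitsch, C.~Trombetti: A sharp
estimate for the first Robin--Laplacian eigenvalue with negative
boundary parameter, \emph{Rend. Lincei Mat. Appl.} \textbf{30}
(2019), 665--676.

\bibitem{bfk} D.~Bucur, P.~Freitas, J.~Kennedy: The Robin problem, in
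\emph{Shape Optimization and Spectral Theory} (A.~Henrot, ed.),
De Gruyter Open, Warsaw 2017.

\bibitem{ex} P.~Exner: An isoperimetric problem for leaky loops and
related mean-chord inequalities, \emph{J. Math. Phys.} \textbf{46}
(2005), 062105.

\bibitem{ef} P.~Exner, M.~Fraas: On geometric perturbations of
critical Schr\"odinger operators with a surface interaction,
\emph{J. Math. Phys.} \textbf{50} (2009), 112101; arXiv:0901.1148.

\bibitem{ehl} P.~Exner, E.M.~Harrell, M.~Loss: Inequalities for means
of chords, with application to isoperimetric problems,
\emph{Lett. Math. Phys.} \textbf{75} (2006), 225--233.

\bibitem{el} P.~Exner, V.~Lotoreichik: A spectral isoperimetric
inequality for cones, \emph{Lett. Math. Phys.} \textbf{107} (2017),
717--732.

\bibitem{emp} P.~Exner, A.~Minakov, L.~Parnovski: Asymptotic
eigenvalue estimates for a Robin problem with a large parameter,
\emph{Port. Math.} \textbf{71} (2014), 141--156.

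\bibitem{fnt} V.~Ferone, C.~Nitsch, C.~Trombetti: On a conjectured
reverse Faber--Krahn inequality for a Steklov-type Laplacian
eigenvalue, \emph{Commun. Pure Appl. Anal.} \textbf{14} (2015),
63--82.

\bibitem{fk} P.~Freitas, D.~Krej\v{c}i\v{r}\'{\i}k: The first Robin
eigenvalue with negative boundary parameter, \emph{Adv. Math.}
\textbf{280} (2015), 322--339.

\bibitem{go} M.~Green, S.~Osher: Steiner polynomials, Wulff flows,
and some new isoperimetric inequalities for convex plane curves,
\emph{Asian J. Math.} \textbf{3} (1999), 659--676.

\bibitem{klv} D.~Krej\v{c}i\v{r}\'{\i}k, V.~Lotoreichik, T.~Vu:
Reverse isoperimetric inequality for the lowest Robin eigenvalue of a
triangle, \emph{Appl. Math. Optim.} \textbf{88} (2023), 63.

\bibitem{lo} V.~Lotoreichik: Spectral isoperimetric inequality for
the $\delta'$-interaction on a contour, arXiv:1810.05457.

\bibitem{os} R.~Osserman: Bonnesen-style isoperimetric inequalities,
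\emph{Amer. Math. Monthly} \textbf{86} (1979), 1--29.

\bibitem{pp} K.~Pankrashkin, N.~Popoff: Mean curvature bounds and
eigenvalues of Robin Laplacians, \emph{Calc. Var. Partial
Differential Equations} \textbf{54} (2015), 1947--1961.

\bibitem{pw} L.E.~Payne, H.F.~Weinberger: Some isoperimetric
inequalities for membrane frequencies and torsional rigidity,
\emph{J. Math. Anal. Appl.} \textbf{2} (1961), 210--216.

\bibitem{sch} R.~Schneider: \emph{Convex Bodies: The Brunn--Minkowski
Theory}, 2nd edition, Cambridge University Press, Cambridge 2014.

\end{thebibliography}

\end{document}
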